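\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[ruled,vlined,linesnumbered,noend]{algorithm2e}
\DontPrintSemicolon
\setlist{itemsep=1pt,parsep=0pt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\|\,#2)}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fam}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\title{Parallel Streaming Sampling from Log-Concave Designs\\ in Near-Optimal Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to polylogarithmic factors, the memory needed to draw a structured random sample from a stream of minibatches. The result holds for sliding and infinite windows, and for every family of sampling designs with log-concave generating polynomials. The answer is the largest number of past elements each of which some future can make more likely than not to be sampled. For samples of size $s$, this is $\widetilde\Theta(s)$ for weighted stratified sampling, random spanning trees and volume sampling, and $\widetilde\Theta(s^2)$ for bases of matroids. A minibatch is absorbed in logarithmically many parallel rounds. The main ingredient is a domain sparsification theorem of nearly linear size for log-concave distributions. Such a theorem was previously known only for strongly Rayleigh distributions.
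\end{abstract}

\section{Introduction}

Suppose data reaches a parallel machine in minibatches. The machine can work on the current minibatch freely, but it can carry only a few elements over to the next one. At any time, it may be asked for a random sample of everything it has seen (an \textbf{infinite window}) or of the last $w$ elements (a \textbf{sliding window}). Tangwongsan and Tirthapura~\cite{TT19} gave efficient parallel algorithms for uniform samples in this model. They asked about other kinds of sampling, naming weighted and stratified sampling.

Both are instances of a broader task, in which the probability of a sample is proportional to the product of its weights times a factor describing how its elements fit together. That factor may enforce a quota for each stratum, require edges to form a spanning tree, reward vectors for spanning a large volume, or require a basis of a matroid. In all these cases the generating polynomial of the distribution is \emph{log-concave}, a property that makes sampling from static data tractable~\cite{ALOV19}.

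This paper asks which of these distributions admit reservoir sampling, and how large the reservoir must be. The difficulty is that the importance of an element depends on elements that have not arrived. In uniform sampling, later arrivals can only make an element less likely to be chosen. In a matroid, they can make it much more likely.

\subsection{Our Contributions}

Let $s$ be the sample size, $W$ the largest window size, and $\eps$ the allowed error in total variation distance. The tilde notation hides powers of $\log(W/\eps)$ and, for sliding windows, logarithms of the numbers in the input.

\smallskip
\noindent\emph{$\rhd$~A Characterization of Memory.}
Call an element \emph{pivotal} if the stream can be continued so that the element belongs to the sample with probability above $1/2$. Let $\kappa$ be the largest number of elements that can be pivotal at the same time. It is not hard to see that $\kappa/4$ elements must be stored. We prove that this is the only obstacle: for every log-concave family, $\widetilde O(\kappa)$ elements suffice (Theorem~\ref{thm:main}). The algorithm handles a minibatch in $O(\log W)$ rounds of parallel tests. It answers a query with $O(\log(W/\eps))$ calls to a static sampler on $\widetilde O(\kappa)$ elements.

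\smallskip
\noindent\emph{$\rhd$~Tight Bounds for the Main Families.}
Estimating $\kappa$ gives the following bounds in both window settings (Theorems~\ref{thm:rayleigh} and~\ref{thm:matroid}).
\begin{center}\small
\begin{tabular}{ll}
\toprule
Family & Elements stored\\
\midrule
Weighted stratified samples & $\widetilde\Theta(s)$\\
Spanning trees on $s+1$ vertices & $\widetilde\Theta(s)$\\
Volume sampling (fixed-size determinantal processes) & $\widetilde\Theta(s)$\\
Bases of binary matroids of rank $s$ & between $\Omega(s^{1.26})$ and $\widetilde O(s^2)$\\
Bases of matroids of rank $s$ & $\widetilde\Theta(s^2)$\\
\bottomrule
\end{tabular}
\end{center}
In the first three rows, a minibatch takes polylogarithmic depth. In the first row, the amortized work per element is also polylogarithmic. We know of no earlier one-pass algorithm that samples a random spanning tree in nearly linear memory.

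\smallskip
\noindent\emph{$\rhd$~Nearly Linear Domain Sparsification.}
Given overestimates of the inclusion probabilities, domain sparsification reduces sampling to a few sampling problems on small random subsets of the ground set. Subsets of size $\widetilde O(s)$ were known to suffice for strongly Rayleigh distributions~\cite{ALV22}. For matroid bases, and for log-concave distributions in general, the best bound we know of is quadratic~\cite{AD20}. We prove the bound $\widetilde O(s)$ for all weighted matroids, and for all log-concave distributions once a single sample is available from preprocessing (Theorem~\ref{thm:resample}).

\smallskip
The last result is the technical core. The proof in~\cite{ALV22} uses negative correlation to keep all inclusion probabilities small as the ground set is thinned, and matroids need not be negatively correlated. We instead let a few probabilities become large. A potential function shows that each unit of excess probability costs a great deal of relative entropy, so the excess shrinks as the sampler converges. The argument uses only the concavity of the logarithm of the generating polynomial.

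Unlike the uniform samplers of~\cite{TT19}, our algorithms read every element and are accurate to within $\eps$ rather than exact. We have not optimized constants or powers of the logarithm.

\subsection{Related Work}

Uniform sampling is well understood for infinite windows~\cite{Vit85}, sliding windows~\cite{BDM02,BOZ09} and parallel minibatches~\cite{TT19}. Successive weighted sampling, which differs from the product weighting used here, has a reservoir algorithm~\cite{ES06} and a distributed minibatch version~\cite{HS19}. Nguyen et al.~\cite{NSS18} study how to allocate a sample among strata. Mahabadi et al.~\cite{MRWZ20} simulate adaptive sampling of vectors in one pass, which approximates volume sampling only within a factor that grows with $s$.

For static data, spanning tree distributions were sparsified to about $s^{1.5}$ edges in~\cite{DPPR17}. The resampling walk that we analyze is a variant of the one in~\cite{AD20,ADVY22,ALV22}. The closest work is that of Anari, Liu and Vuong~\cite{ALV22}. From it we take the plan of combining entropic independence~\cite{AJK22} with control of inclusion probabilities along a localization process (see also~\cite{CE22}). For the first three rows of the table, which are strongly Rayleigh, their theorem already gives sparsification of the right size.

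Our data structure uses merge-and-reduce~\cite{BS80}. Its space analysis uses the leave-one-out argument behind the sampling lemmas of~\cite{GW01,CLM15}. The parameter $\kappa$ resembles non-redundancy and chain length, which govern the sparsification of constraint systems~\cite{BG25}. Our hard matroids are built from expanding set systems by uncrossing, an idea of Balcan and Harvey~\cite{BH11}.

\section{Preliminaries and Notation}

All polynomials are multi-affine with nonnegative coefficients. For $g(z)=\sum_S c_S\prod_{j\in S}z_j$, write $F=\ln g$. We call $g$ \emph{log-concave} if $F$ is concave on the nonnegative orthant. For $x\ge0$ with $g(x)>0$, let $\mu_x$ be the distribution giving $S$ probability $c_S\prod_{j\in S}x_j/g(x)$.

For a distribution $\nu$ on sets, $\nu[j]$ is the inclusion probability of $j$, and $\nu[I]=\sum_{j\in I}\nu[j]$. Thus $\mu_x[j]=x_j\partial_jF(x)$. The indicator vector of $I$ is $\one_I$. Products, quotients and inequalities of vectors are coordinatewise. By Jensen's inequality, for $z>0$,
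\begin{equation}\label{eq:jensen}
F(xz)-F(x)=\ln\E_{\mu_x}\prod_{j\in S}z_j\ \ge\ \sum_j\mu_x[j]\ln z_j .
\end{equation}

We use the standard properties of relative entropy: the chain rule, joint convexity, data processing, Pinsker's inequality, and
\begin{equation}\label{eq:dv}
\E_\nu f\le \KL{\nu}{\mu}+\ln\E_\mu e^f .
\end{equation}
For $a,b\ge 0$, let $\varphi(a,b)=a\ln(a/b)-a+b=\sup_{z>0}\{a\ln z-b(z-1)\}$. Taylor's theorem gives
\begin{equation}\label{eq:phi}
(a-b)^2\le 2\max(a,b)\,\varphi(a,b).
\end{equation}
Part (a) of the next lemma is entropic independence~\cite{AJK22}.

\begin{lemma}\label{lem:ent}
Let $g$ be log-concave, $g(x)>0$, and $b_j=\mu_x[j]$.
\begin{enumerate}[label=(\alph*)]
\item Every distribution $\nu$ satisfies $\sum_j\varphi(\nu[j],b_j)\le\KL{\nu}{\mu_x}$.
\item If $v\ge0$ and $a_j=x_j\partial_jF(x+v)$, then $\sum_j\varphi(b_j,a_j)\le F(x+v)-F(x)$.
\end{enumerate}
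\end{lemma}
\begin{proof}
Let $z>0$. Concavity gives $F(xz)-F(x)\le\sum_jb_j(z_j-1)$. Hence, by~\eqref{eq:dv},
\[
\sum_j\bigl(\nu[j]\ln z_j-b_j(z_j-1)\bigr)\le\KL{\nu}{\mu_x}.
\]
Next, by~\eqref{eq:jensen}, monotonicity and concavity,
\[
F(x)+\sum_jb_j\ln z_j\le F(xz+v)\le F(x+v)+\sum_ja_j(z_j-1).
\]
Taking the supremum over $z$ gives both parts.
\end{proof}

\paragraph{Designs.}
A \emph{design} with sample size $s$ is a finite set of \emph{items} together with a polynomial $g_V$ for every subset $V$ of the items. The polynomial $g_V$ has one variable per item of $V$. It is nonzero, log-concave, and homogeneous of degree at most $s$. We require \emph{consistency}: for $V'\subseteq V$, setting the variables outside $V'$ to zero in $g_V$ gives either $0$ or $g_{V'}$. A \emph{family} $\fam$ is a set of designs closed under restriction to a subset of the items. There are two main examples.
\begin{itemize}
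\item \emph{Matroids.} Here $g_V$ sums the monomials of the maximal independent subsets of $V$, and is log-concave by~\cite{AOV18}. Graphs give random spanning trees (forests, if the graph is disconnected). Partition matroids give \emph{stratified sampling}, in which stratum $\sigma$ has quota $s_\sigma$ and $\sum_\sigma s_\sigma=s$.
\item \emph{Volume sampling.} Items are real vectors. The polynomial $g_V$ sums over subsets of size $\min(s,\operatorname{rank}V)$, with their Gram determinants as coefficients. It is real stable, and hence log-concave~\cite{BBL09,BH20}.
\end{itemize}

\paragraph{Streams.}
Each stream \emph{element} $i$ has an item and a weight $w_i>0$. Items may repeat. Let $X$ be a sequence of elements with item set $V$. Define $g_X$ by substituting in $g_V$, for each item, the sum of $w_iz_i$ over the elements having that item. The result is multi-affine and log-concave. A \emph{sample from $X$} is a subset of $X$ drawn with probability proportional to its coefficient in $g_X$. A \emph{static sampler} draws such a sample from a sequence held in memory.

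An algorithm knows $\fam$, but it can inspect the design only on the items of the elements it holds. As in~\cite{TT19}, space is the expected number of elements kept between minibatches. Our algorithm keeps polylogarithmically many additional bits per element. The stream and the queries do not depend on the algorithm's random choices.

\section{Parallel Sampling from Sliding and Infinite Windows}

The task is to support two operations. The operation \texttt{insert}$(B)$ absorbs a minibatch. The operation \texttt{sample}$(w)$ returns a set whose distribution is within total variation distance $\eps$ of a sample from the last $w$ elements. In the sliding setting, any $w\le W$ may be queried. In the infinite setting, the stream has at most $W$ elements and the query covers all of them.

\begin{definition}
For an element $i$ of a sequence, \emph{the window of $i$} is the whole sequence in the infinite setting, and is $i$ with everything after it in the sliding setting. Consider a sequence $X$ with the design on its items. An element $i\in X$ is \emph{pivotal} if one can extend the design within $\fam$ and append elements to $X$ so that a sample from the window of $i$ contains $i$ with probability greater than $1/2$.

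Let $\kappa$ be the maximum number of pivotal elements in a sequence. In the sliding setting, $\kappa=\kappa(\Delta)$ is the maximum over sequences whose weights differ by a factor of at most $\Delta\ge2$.
\end{definition}

In the sliding setting, space is measured on streams whose weights so far differ by a factor of at most $\Delta$. Correctness is required whatever weights arrive. We assume $1\le\kappa<\infty$.

To allow efficient implementations, the algorithm accesses pivotality through a \emph{screening rule}. This is any deterministic rule that \emph{marks} some elements of a sequence, including all the pivotal ones. Let $n=2^h$ be the least power of two with $n\ge\max(W,2)$. We apply the rule only to subsequences of the stream whose weights have been multiplied by factors in $[1,n^2]$. The rule has \emph{size} $\kappa^*\ge1$ if it marks at most $\kappa^*$ elements of any such sequence.

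Throughout, $0<\eps\le1/4$, and $L$ is the least power of two with $L\ge C_0\ln(n/\eps)$, where $C_0$ is a sufficiently large absolute constant.

\begin{theorem}\label{thm:main}
The following hold for every family of designs, in either window setting.
\begin{enumerate}[label=(\roman*)]
\item Every algorithm needs space at least $\min(\kappa,W-s)/4$.
\item Given a screening rule of size $\kappa^*$, there is a data structure with space $O(\kappa^*L^7)$. An \texttt{insert} takes $O(\log W)$ rounds of parallel calls to the rule, with $O(L^2)$ calls per stream element, amortized. A \texttt{sample} takes $L+1$ calls to a static sampler, on sequences of expected length $O(\kappa^*L^6)$.
\item There is a screening rule of size $O(\kappa L)$. Hence, for $W\ge\kappa+s$, the optimal space lies between $\kappa/4$ and $O(\kappa L^8)$.
\end{enumerate}
\end{theorem}

We first prove (i) and (iii). We then describe a sampler that needs overestimates of the inclusion probabilities, and show how to obtain these in one pass.

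\subsection{Memory Lower Bound}

\begin{observation}\label{obs:sub}
An element that is pivotal in $X$ is pivotal in every subsequence of $X$ containing it.
\end{observation}

Indeed, the elements removed from its window can be appended again, and the order within a window does not affect the sample.

This gives (iii). Mark exactly the pivotal elements. In the infinite setting, this rule has size $\kappa$. In the sliding setting, a sequence with weight ratio $\Delta n^2$ splits into $2h+1$ subsequences of ratio at most $\Delta$, so the size is at most $(2h+1)\kappa$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
By Observation~\ref{obs:sub}, there is a sequence $X$ of $m=\min(\kappa,W-s)$ elements, all pivotal. Present it as the first minibatch.

Fix $i\in X$, a continuation $Y$ witnessing that $i$ is pivotal, and a sample $S$ from the resulting window of $i$. Some $B\subseteq Y$ with $|B|\le s$ has $\Pr[i\in S\mid S\cap Y=B]>1/2$. Let the second minibatch be $B$, with its weights multiplied by a large factor. By consistency, as the factor grows, a sample from the window of $i$ converges to this conditional distribution. So the algorithm must be able to output $i$ with probability above $1/2-\eps\ge1/4$.

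The state after $X$ does not depend on the second minibatch. Thus every $i\in X$ is retained with probability at least $1/4$.
\end{proof}

Compression does not avoid this bound. Suppose each element carries $b\ge8$ independent random bits that must be reported with it. By Fano's inequality, the state holds at least $b/4-1$ bits of information about each element, and so has $\Omega(mb)$ bits.

\subsection{Simple Resampling Algorithm}

Let $g$ be a nonzero log-concave polynomial in $n$ variables, some of which may be unused. Let $\mu=\mu_{\one}$, $p_j=\mu[j]$, and $K=2^{35}L^4$. Suppose we are given powers of two $q_j\in[n^{-2},1]$ with
\begin{equation}\label{eq:over}
q_j\ge\min(1,Kp_j)\qquad\text{for all }j .
\end{equation}
Algorithm~\ref{alg:resample} repeatedly adds random elements to the current sample and samples again from the union. It suits streams because the sets $R_k$ can be drawn in advance.

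\begin{algorithm}[ht]
\caption{\textsc{Resample}$(S_0)$}\label{alg:resample}
\For{$k=1,\dots,L$}{
Let $R_k$ contain each $j$ independently with probability $q_j$\;
$U\gets S_{k-1}\cup R_k$\;
Draw $S_k$ from $\mu_y$, where $y=\one_U/q$\;
}
\Return{$S_L$}
\end{algorithm}

An \emph{anchor} is a set $Z\subseteq\{j:q_j=1\}$ such that
\begin{equation}\label{eq:anchor}
\partial_jg(x)\le e^{L^2}g(x)\qquad\text{for all $j$ and all }x\ge\one_Z .
\end{equation}
Raising one coordinate at a time shows that $g(\one)\le(1+e^{L^2})^n g(\one_Z)$. In particular, $g(\one_Z)>0$.

\begin{theorem}\label{thm:resample}
Assume~\eqref{eq:over}.
\begin{enumerate}[label=(\alph*)]
\item If $Z$ is an anchor and $S_0\sim\mu_{\one_Z}$, then $S_L$ is within total variation distance $\eps/2$ of $\mu$.
\item If $S_0\sim\mu$, then $(S_0,S_L)$ is within total variation distance $\eps/2$ of two independent samples from $\mu$. No anchor is needed.
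\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:analysis}. If $g$ has degree $s$ and the $p_j$ are known within a constant factor, then each $R_k$ can be taken to have expected size $O(sL^4)$.

For a weighted matroid, a maximum-weight basis $Z$ is an anchor. Any $j\notin Z$ is spanned by the members of $Z$ that are at least as heavy, so every basis containing $j$ can exchange $j$ for one of them. Each basis results from at most $s$ such exchanges. Thus $\partial_jg(x)\le s\,g(x)$ for $x\ge\one_Z$. This gives the sparsification results stated in the introduction.

\subsection{Screening Elements}

Fix a query. Let $g$ be the polynomial of the queried window, and let $p_i$ be the inclusion probabilities. For an element $i$ of this window, write $g=g_0+z_ig_1$, where $g_0$ and $g_1=\partial_ig$ do not involve $z_i$.

We describe a reweighted subsequence $X$ of the stream so far by multipliers $x_j$. Element $j$ has weight $x_jw_j$ in $X$, and $x_j=0$ if $j\notin X$. Let $\bar x$ be the restriction of $x$ to the elements of the queried window other than $i$.

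\begin{lemma}\label{lem:unmarked}
If $i\in X$ is unmarked in $X$, then $x_i\,g_1(y)\le g_0(y)$ for all $y\ge\bar x$.
\end{lemma}
\begin{proof}
By continuity, we may assume $y>0$. The window of $i$ in $X$ lies inside the queried window. For each $j\ne i$ in the queried window, append a copy of $j$ if needed, so that $j$ and its copy have total weight $y_jw_j$ in the window of $i$. That window now has the same items as the queried one. A sample from it contains $i$ with probability $x_ig_1(y)/(g_0(y)+x_ig_1(y))$. This is at most $1/2$, because $i$ is not pivotal.
\end{proof}

A sparse random subsequence need not approximate the final inclusion probabilities. The next lemma shows that screening it is nevertheless unlikely to miss an important element.

\begin{lemma}\label{lem:pilot}
Suppose $x_i=1/r$ with $0<r\le p_i/2$, and the other multipliers are independent with $\E x_j\le1$. Then $i$ is marked in $X$ with probability at least $1/2$.
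\end{lemma}
\begin{proof}
Define
\[
c(\bar x)=\inf\{g_0(y)/g_1(y):\ y\ge\bar x,\ y>0\}.
\]
This function is nonnegative and nondecreasing. We claim that it is concave in each coordinate $j$ separately.

Fix the coordinates of $y$ other than $y_j$. The ratio then has the form $(\alpha+\beta y_j)/(\gamma+\delta y_j)$ with nonnegative coefficients. On $(0,\infty)$, such a function is either nondecreasing and concave, or nonincreasing. Its infimum over $y_j\ge\bar x_j$ is concave in $\bar x_j$ in the first case and constant in the second. An infimum of concave functions is concave, which proves the claim.

Applying Jensen's inequality one coordinate at a time gives $\E c(\bar x)\le c(\one)\le1/p_i$. If $i$ is unmarked, then $c(\bar x)\ge1/r$ by Lemma~\ref{lem:unmarked}. By Markov's inequality, this has probability at most $r/p_i\le1/2$.
\end{proof}

\subsection{Handling Minibatch Arrival}

A \emph{block of height $d\le h$} is a dyadic interval of $2^d$ stream positions. On arrival, element $i$ forms a block of height $0$. It receives a \emph{rate} $r_i=1$, a \emph{flag}, and independent uniform labels $u_{i,d,k}\in[0,1]$ for $1\le d\le h+1$ and $1\le k\le L$. Labels are compared only with powers of two that are at least $n^{-2}$, so $O(\log n)$ bits of each suffice.

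The rates will give the overestimates~\eqref{eq:over}, and the flagged elements will form an anchor. Both are thinned by Algorithm~\ref{alg:merge} when two sibling blocks are merged. Each height uses its own labels, so the decisions made at one height do not bias the random subsequences used later. We write $P+i$ for $P\cup\{i\}$, in stream order.

\begin{algorithm}[ht]
\caption{\textsc{Merge}, forming a block of height $d$}\label{alg:merge}
For $k=1,\dots,L$, let $P_k=\{j\text{ in the block}: u_{j,d,k}\le r_j\}$\;
Let $P_0$ contain each flagged element of the block independently with probability $1/4$\;
\For{each stored element $i$ of the block \textbf{\upshape in parallel}}{
For $k=1,\dots,L$, screen $P_k+i$ with weights $w_j/r_j$, using the rates from before the merge\;
\lIf{$i$ is unmarked in all $L$ sequences}{$r_i\gets r_i/4$}
\lIf{$i\notin P_0$ and $i$ is unmarked in $P_0+i$ with weights $w_j$}{clear the flag of $i$}
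Keep $i$ only if it is flagged, or $u_{i,d',k}\le r_i$ for some $k$ and $d<d'\le h$, or $u_{i,h+1,k}\le8Kr_i$ for some $k$\;
}
\end{algorithm}

The operation \texttt{insert} runs rounds $d=1,\dots,h$. Round $d$ forms all newly completed blocks of height $d$ in parallel. Finally, it drops all blocks of height $h$ except the newest. At most $h+1$ blocks remain, and they cover every window that can be queried.

Rates never increase and flags never return, so a discarded element would belong to no later $P_k$. For the analysis, we may therefore pretend that its rate continues to be updated by the same rule.

\begin{lemma}\label{lem:space}
In every block, $\E\sum_ir_i\le2L\kappa^*$, and the expected number of flagged elements is at most $6\kappa^*$.
\end{lemma}
\begin{proof}
Both bounds hold at height $0$. For a merge, condition on the random choices of the lower heights. Whether $i$ is marked in $P_k+i$ is independent of whether $i\in P_k$. So for $k\ge1$,
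\[
\sum_ir_i\Pr[i\text{ is marked in }P_k+i]=\E\,|\{i\in P_k:i\text{ is marked in }P_k\}|\le\kappa^* .
\]
The new sum of rates therefore has expectation at most a quarter of the old sum plus $L\kappa^*$. By induction on the two halves, this is at most $\frac14\cdot4L\kappa^*+L\kappa^*$.

The same identity for $P_0$ shows that, in expectation, at most $3\kappa^*$ flagged elements $i\notin P_0$ are marked in $P_0+i$. Hence at most $\frac14\cdot12\kappa^*+3\kappa^*$ flags remain in expectation.
\end{proof}

\subsection{Answering a Query}

Let $Z$ be the set of flagged elements in the queried window. Put $q_i=1$ for $i\in Z$, and $q_i=\min(1,8Kr_i)$ for the other elements of the window. Let $R_k$ consist of the window's elements with $u_{i,h+1,k}\le q_i$. All of these elements are stored. The operation \texttt{sample} draws $S_0\sim\mu_{\one_Z}$ and runs \textsc{Resample} with these sets $R_k$.

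\begin{lemma}\label{lem:rates}
With probability at least $1-\eps/2$, the $q_i$ satisfy~\eqref{eq:over}.
\end{lemma}
\begin{proof}
Consider a merge involving $i$, and condition on the lower heights. If $r_i\le p_i/2$, then Lemma~\ref{lem:pilot} applies independently to each $P_k+i$, so $r_i$ decreases with probability at most $2^{-L}$. Except with probability $nh2^{-L}\le\eps/2$, no rate decreases in such a situation. In that case $r_i\ge p_i/8$ for all $i$.
\end{proof}

\begin{lemma}\label{lem:anchor}
The set $Z$ is always an anchor.
\end{lemma}
\begin{proof}
Let $Z_d$ consist of the window's elements that did not lose their flag in any merge of height at most $d$. Then $Z_0$ is the window and $Z_h=Z$. We show by induction that
\[
\partial_ig(y)\le(3n)^dg(y)\qquad\text{for all $i$ and all }y\ge\one_{Z_d}.
\]
For $d=0$, this holds because $y_i\partial_ig(y)\le g(y)$.

Let $d\ge1$. For $j\in Z_{d-1}$ and all $y\ge\one_{Z_d}$, we have $\partial_jg(y)\le g(y)$. If $j\in Z_d$, this is because $y_j\ge1$. Otherwise it is Lemma~\ref{lem:unmarked} for $P_0+j$, since the members of $P_0$ in the window lie in $Z_d$.

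Now let $y\ge\one_{Z_d}$ and $y'=y+\one_{Z_{d-1}}/n$. Raising one coordinate at a time gives $g(y')\le(1+1/n)^ng(y)\le3g(y)$. Since $ny'\ge\one_{Z_{d-1}}$, induction and homogeneity give
\[
\partial_ig(y)\le\partial_ig(y')\le n(3n)^{d-1}g(y')\le(3n)^dg(y).
\]
Finally, $(3n)^h\le e^{L^2}$.
\end{proof}

\subsection{Total Cost}

We now prove Theorem~\ref{thm:main}(ii). The labels of height $h+1$ are independent of all rates and flags. Conditioned on the rates and flags, the sets $R_k$ are thus distributed as in Algorithm~\ref{alg:resample}. Lemmas~\ref{lem:rates} and~\ref{lem:anchor} and Theorem~\ref{thm:resample}(a) bound the error by $\eps$.

Every set $U$ contains $Z$, and $g(\one_Z)>0$. By consistency, each draw is therefore a call to a static sampler on a reweighted sequence of stored elements. (If that sampler is approximate, the errors of its $L+1$ calls are added.) By Lemma~\ref{lem:space}, each $R_k$ has expected size $O(hKL\kappa^*)=O(\kappa^*L^6)$. Also $|S_{k-1}|\le|Z|\le|R_k|$.

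Unused labels are independent of the rates, so an unflagged element of rate $r_i$ is kept with probability at most $(h+8K)Lr_i$. Summing over $h+1$ blocks gives space $O(\kappa^*L^7)$. Each element takes part in at most $h$ merges, with $L+1$ calls to the rule in each. The remaining steps compare labels and pack arrays, which takes polylogarithmic depth and polylogarithmic amortized work per element. \qed

\section{Analysis of Resampling}\label{sec:analysis}

This section proves Theorem~\ref{thm:resample} by showing that each iteration reduces the relative entropy to $\mu$ by a constant factor, up to a negligible error. We reveal the set $U$ gradually, and postpone any element whose inclusion probability is currently large. A potential function limits the number of postponed elements, and the anchor limits the cost of revealing them at the end. Set
\[
\lambda=2^{16}L^3,\qquad A=2^{17}\lambda L=K/4,\qquad\theta=8/A,\qquad T=32Ln .
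\]
Let $\Lambda=\{j:q_j<1\}$. For $j\in\Lambda$, we have $p_j\le q_j/K$.

\subsection{Revealing the Set Gradually}

Define a probability measure $P$ as follows. Draw $S\sim\mu$. Give each $j\in\Lambda$ a list of $\log_2(1/q_j)\le L$ coins with values $\pm1$. They all equal $+1$ if $j\in S$, and they are independent and fair otherwise. Let $U$ consist of the elements with no coin equal to $-1$, and put $y=\one_U/q$.

Given $S$, the set $U$ is distributed as $S\cup R_k$. As a function of $S$, the likelihood of $U$ is proportional to $\prod_{j\in S}y_j$. The same is true of the likelihood of all the coins. So $S$ has conditional distribution $\mu_y$, given either $U$ or all the coins.

Independently, draw uniform indices $j_0,\dots,j_{T-1}\in\{1,\dots,n\}$. Start from $x^0=\one$. At time $t$, an element $j\in\Lambda$ is \emph{open} if $0<x^t_j<1/q_j$. An open element is \emph{active} if $\mu_{x^t}[j]\le\theta$, and \emph{blocked} otherwise. If $j_t$ is active, read its next coin $\xi$ and multiply its coordinate by $1+\xi$ to obtain $x^{t+1}$. Otherwise, let $x^{t+1}=x^t$.

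The \emph{history} at time $t$ consists of the indices used and the coins read so far. Given $S$, a coin of $j$ equals $\xi$ with probability $(1+\xi\one_S(j))/2$. By Bayes' rule, $S$ has distribution $\mu_{x^t}$ given the history. The next coin of an active $j$ then has distribution $\pi_b$, where
\[
\pi_b(\xi)=(1+\xi b)/2\qquad\text{and}\qquad b=\mu_{x^t}[j].
\]
Let $J$ be the set of elements still open at time $T$. The vectors $x^T$ and $y$ agree outside $J$.

\subsection{A Potential for Large Inclusion Probabilities}

For $I\subseteq\Lambda$ and $g(x)>0$, define
\[
v_I=A\one_I/q,\qquad Y_I(x)=F(x+v_I)-F(x),\qquad\Psi(x)=\max_{I\subseteq\Lambda}\bigl(Y_I(x)-|I|\bigr).
\]
Both $Y_I$ and $\Psi$ are nonnegative. The potential $\Psi$ measures what can be gained by giving large weights to a few elements. It also controls the gain from any other increase of the weights in $\Lambda$.

\begin{lemma}\label{lem:round}
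If $v\ge0$ is supported on $\Lambda$, then $F(x+v)-F(x)\le\Psi(x)+\frac eA\sum_jq_jv_j$.
\end{lemma}
\begin{proof}
Write $\partial^I=\prod_{j\in I}\partial_j$. Since $g$ is multi-affine,
\[
\rho(I)=\frac{\partial^Ig(x)\prod_{j\in I}v_j}{g(x+v)}
\]
is a distribution on subsets of the support of $v$. Let $m_j=\rho[j]$. For such a subset $I$,
\[
g(x+v_I)\ge\partial^Ig(x)\prod_{j\in I}\frac A{q_j}=g(x+v)\,\rho(I)\prod_{j\in I}\frac A{q_jv_j}.
\]
By subadditivity, the entropy of $\rho$ is at most $\sum_jm_j\ln(e/m_j)$. Taking logarithms and averaging over $I\sim\rho$ gives
\[
\Psi(x)\ge\E_\rho\bigl[Y_I(x)-|I|\bigr]\ge F(x+v)-F(x)+\sum_{j:v_j>0}m_j\ln\frac{Am_j}{e^2q_jv_j}.
\]
To finish, use $m\ln(m/c)\ge-c/e$ in each term.
\end{proof}

Suppose $x\le\one/q$ and $I\subseteq\Lambda$. Take $v=x\one_I$. By~\eqref{eq:jensen}, $(\ln2)\mu_x[I]\le\Psi(x)+e|I|/A$. Since $e/(A\ln2)\le\theta/2$,
\begin{equation}\label{eq:mass}
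\mu_x[I]\le2\Psi(x)+\theta|I|/2 .
\end{equation}
Applying this to the blocked elements gives
\begin{equation}\label{eq:blocked}
\theta\cdot|\{j:j\text{ is blocked at time }t\}|\le4\Psi(x^t).
\end{equation}

\begin{lemma}\label{lem:potential}
For every $t\le T$, we have $\E_Pe^{\lambda\Psi(x^t)}\le1+e^{-L}$. Consequently, $P(\Psi(x^t)\geq\theta/8)\le e^{-L/2}/(Ln)^3$.
\end{lemma}
\begin{proof}
Let $\lambda_t=\lambda(2-t/T)$, and set
\[
\Gamma_t(I)=\exp\bigl(\lambda_tY_I(x^t)-\lambda|I|\bigr),\qquad\Gamma_t=\sum_{I\subseteq\Lambda}\Gamma_t(I)\ \ge\ e^{\lambda\Psi(x^t)}.
\]
By concavity, $Y_I(\one)\le\sum_{j\in I}Ap_j/q_j\le|I|/4$. Hence $\Gamma_0\le(1+e^{-\lambda/2})^n$.

Fix the history at time $t$ and a set $I$. Write $x=x^t$, $b_j=\mu_x[j]$ and $a_j=x_j\partial_jF(x+v_I)$. Reading a coin $\xi$ of an active $j$ multiplies $e^{Y_I}$ by
\[
\eta=\frac{1+\xi a_j}{1+\xi b_j}.
\]
Since $\xi\sim\pi_{b_j}$ and $b_j\le\theta$, we have $\E\eta=1$, $\eta\le2$, and $|\eta-1|\le2|a_j-b_j|$. There are two cases.

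\begin{itemize}
\item \emph{Case I: $a_j\le100/A$.} Then $\lambda_{t+1}|\eta-1|\le1$. We use $\eta\le e^{\eta-1}$, the bound $e^u\le1+u+u^2$ for $|u|\le1$, and~\eqref{eq:phi}:
\[
\E\,\eta^{\lambda_{t+1}}\le1+16\lambda^2(a_j-b_j)^2\le1+\frac{3200\lambda^2}A\varphi(b_j,a_j).
\]
Each index is chosen with probability $1/n$. By Lemma~\ref{lem:ent}(b), the indices of this case and the inactive indices together contribute at most
\[
e^{\lambda_{t+1}Y_I(x)-\lambda|I|}\Bigl(1+\frac{3200\lambda^2}{An}Y_I(x)\Bigr)\le\Gamma_t(I)
\]
to $\E\,\Gamma_{t+1}(I)$. The last step holds because $3200\lambda^2/(An)\le\lambda/T=\lambda_t-\lambda_{t+1}$.

\item \emph{Case II: $a_j>100/A$.} Then $j\notin I$, since $j\in I$ would give $a_j\le x_j/(x_j+A/q_j)\le1/A$. Moreover,
\[
Y_{I+j}(x)-Y_I(x)=\ln\Bigl(1+\frac A{q_j}\partial_jF(x+v_I)\Bigr)\ge\ln(1+Aa_j)\ge\ln100 .
\]
So, whatever the coin shows,
\[
\Gamma_{t+1}(I)\le2^{\lambda_t}\Gamma_t(I)\le50^{-\lambda_t}e^\lambda\,\Gamma_t(I+j)\le e^{-\lambda}\Gamma_t(I+j).
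\]
\end{itemize}

For fixed $j$, the sets $I+j$ arising in Case II are distinct. Summing over $I$ therefore shows that the conditional expectation of $\Gamma_{t+1}$ is at most $(1+e^{-\lambda})\Gamma_t$. Hence
\[
\E_P\Gamma_t\le\exp(ne^{-\lambda/2}+Te^{-\lambda})\le1+e^{-L}.
\]
In particular, $\E_P\Psi(x^t)\le e^{-L}/\lambda$. The second claim follows from Markov's inequality, because $8/(\theta\lambda)=2^{17}L$ and $C_0$ is large.
\end{proof}

\subsection{Entropy Contraction}

Suppose that in some iteration $U$ has distribution $Q_U$, and let $H=\KL{Q_U}{P_U}<\infty$. Let $Q$ be the measure on the whole experiment whose density with respect to $P$ is $Q_U(U)/P_U(U)$. It has three properties:
\begin{itemize}
\item $\KL QP=H$.
\item The indices are still uniform, and independent of one another, of $S$ and of the coins.
\item Given all coins and indices, $S$ still has distribution $\mu_y$. So the distribution $\nu'$ of $S$ under $Q$ is the output distribution of the iteration.
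\end{itemize}
Define
\[
\Phi=\sum_{j\in\Lambda}(\mu_y[j]-\theta)_+,\qquad\Xi=64L\,\Phi+\KL{\mu_y}{\mu_{x^T}}.
\]

\begin{lemma}\label{lem:contract}
$\KL{\nu'}\mu\le\frac58H+\E_Q\Xi$.
\end{lemma}
\begin{proof}
Let $\nu_t$ be the distribution of $S$ under $Q$ given the history at time $t$, and let $H_t=\E_Q\KL{\nu_t}{\mu_{x^t}}$. Let $G_t$ be the relative entropy between the distributions of this history under $Q$ and $P$. By the chain rule, $G_t+H_t$ is the relative entropy for the history and $S$ together, so $G_t+H_t\le H$. We have $H_0=\KL{\nu'}\mu$. By convexity, $H_T\le\E_Q\KL{\mu_y}{\mu_{x^T}}$.

Given the history and an active index $j_t=j$, let $a=\nu_t[j]$ and $b=\mu_{x^t}[j]$. Let $\pi$ be the distribution of the next coin under $Q$. In the expectations below, an inactive index contributes zero. The chain rule gives
\[
G_{t+1}-G_t=\E_Q\KL\pi{\pi_b},\qquad (G_{t+1}+H_{t+1})-(G_t+H_t)\ge\E_Q\KL\pi{\pi_a}.
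\]
The inequality uses joint convexity: averaging the distribution of the coin given $S$ over $S\sim\nu_t$ yields $\pi$ for $Q$ and $\pi_a$ for $P$.

By~\eqref{eq:dv} with $f=2\ln(\pi_a/\pi_b)$,
\[
\KL\pi{\pi_b}-\KL\pi{\pi_a}=\E_\pi\ln\frac{\pi_a}{\pi_b}\le\frac12\KL\pi{\pi_b}+\frac12\ln\Bigl(1+\frac{(a-b)^2}{1-b^2}\Bigr).
\]
Since $b\le\theta$, it follows that
\begin{equation}\label{eq:step}
H_t-H_{t+1}\le\frac12(G_{t+1}-G_t)+\frac1n\E_Q\sum_{j\text{ active}}\bigl(\nu_t[j]-\mu_{x^t}[j]\bigr)^2 .
\end{equation}

If $a\le2\theta$, then $(a-b)^2\le4\theta\varphi(a,b)$ by~\eqref{eq:phi}. By Lemma~\ref{lem:ent}(a), these terms of the sum have expected total at most $4\theta H_t\le4\theta H$. If $a>2\theta$, then $(a-b)^2\le a\le2(a-\theta)$. Here $a$ is the conditional $Q$-expectation of $\mu_y[j]$, so by Jensen's inequality these terms have expected total at most $2\E_Q\Phi$.

Summing~\eqref{eq:step} over $t<T$ gives
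\[
H_0\le H_T+H/2+32L\,(4\theta H+2\E_Q\Phi).
\]
The lemma follows because $128L\theta\le1/8$.
\end{proof}

\subsection{The Postponed Elements}

Call $j$ \emph{unlucky} if it belongs to $J$ although it was active at $T/2$ or more of the times $t<T$. At each such time, it is chosen with probability $1/n$ independently of the past, under both $P$ and $Q$. An unlucky element is chosen fewer than $L$ times in the first $16Ln$ of these trials. By the Chernoff bound, this has probability at most $e^{-2L}$.

Every other member of $J$ was blocked at least $T/2$ times. By~\eqref{eq:blocked},
\begin{equation}\label{eq:J}
\theta\,\E_Q|J|\le\frac8T\sum_{t<T}\E_Q\Psi(x^t)+ne^{-2L}.
\end{equation}

\begin{lemma}\label{lem:xi}
If there is an anchor, then $\E_Q\Xi\le H/8+e^{-L/2}$.
\end{lemma}
\begin{proof}
Write $x=x^T$, $M=\Psi(x)+\theta|J|$, and $N=L^2M+e^{-L}$. We first prove that $\Xi\le525LN$ always holds.

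Let $x(u)$ be $x$ with its coordinates in $J$ multiplied by $e^{-u}$. By~\eqref{eq:mass}, $\mu_x[J]\le2M$. So~\eqref{eq:jensen} gives $F(x(2L^2))\ge F(x)-4L^2M$. The coordinates of $x(2L^2)$ in $J$ sum to at most $n^3e^{-2L^2}$. The anchor is disjoint from $\Lambda$, so by~\eqref{eq:anchor}, lowering these coordinates to zero reduces $F$ by at most $n^3e^{-L^2}\le e^{-L}$. The resulting vector is at most $y$. Therefore
\begin{equation}\label{eq:drop}
F(x)-F(y)\le4N .
\end{equation}

For $I\subseteq\Lambda$, we have $y+y\one_I\le x+(\one_J+\one_I)/q$. By~\eqref{eq:jensen}, Lemma~\ref{lem:round} and~\eqref{eq:drop},
\[
(\ln2)\,\mu_y[I]\le F(y+y\one_I)-F(y)\le\Psi(x)+\frac eA(|I|+|J|)+4N\le\frac eA|I|+5N .
\]
Hence $\mu_y[I]\le\theta|I|/2+8N$. This gives $\Phi\le8N$ and $\mu_y[J]\le9N$. Since $y_j/x_j\le n^2\le e^L$ on $J$,
\[
\KL{\mu_y}{\mu_x}=\sum_{j\in J\cap U}\mu_y[j]\ln\frac{y_j}{x_j}+F(x)-F(y)\le13LN .
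\]
Together these give $\Xi\le525LN$.

By~\eqref{eq:dv} and Lemma~\ref{lem:potential}, $\E_Q\Psi(x^t)\le(H+e^{-L})/\lambda$ for all $t$. With~\eqref{eq:J}, this yields $\E_QM\le9H/\lambda+e^{-L}$. Thus
\[
\E_Q\Xi\le\frac{4725L^3}\lambda H+O(L^3e^{-L})\le\frac H8+e^{-L/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resample}]
If an iteration starts from distribution $\nu$, then $H\le\KL\nu\mu$ by data processing.

(a) By Lemmas~\ref{lem:contract} and~\ref{lem:xi}, $\KL{\nu'}\mu\le\frac34\KL\nu\mu+e^{-L/2}$. The initial relative entropy is $F(\one)-F(\one_Z)\le2nL^2$. After $L$ iterations, it is at most $2nL^2(3/4)^L+4e^{-L/2}\le\eps^2/2$. Pinsker's inequality finishes the proof.

(b) Consider the event that no element is unlucky and $\Psi(x^t)<\theta/8$ for all $t\le T$. It is determined by the final history. On this event, \eqref{eq:mass} gives $\mu_{x^t}[j]\le\theta$ for all $t$ and all $j\in\Lambda$. So nothing is ever blocked, $J=\emptyset$, and $\Xi=0$. By Lemma~\ref{lem:potential}, the event fails with $P$-probability at most $(T+1)e^{-L/2}/(Ln)^3+ne^{-2L}$.

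We always have $\Phi\le n$. Given any final history, the $P$-expectation of $\KL{\mu_y}{\mu_{x^T}}$ is a mutual information between $S$ and $U$, and so is at most $n$. Hence $\E_P\Xi\le e^{-L/2}$.

Apply Lemma~\ref{lem:contract} to iteration $k$ conditioned on $S_0$, and average over $S_0$. The walk is stationary, so the measures $Q$ average to $P$. We obtain, for the mutual information,
\[
\mathrm I(S_0;S_k)\le\tfrac58\,\mathrm I(S_0;S_{k-1})+e^{-L/2}.
\]
Since $\mathrm I(S_0;S_0)\le n$, we get $\mathrm I(S_0;S_L)\le\eps^2/2$, and Pinsker's inequality applies again.
\end{proof}

\section{Parallel Sampling from Specific Designs}

It remains to find screening rules and to estimate $\kappa$. In all the families below, $\kappa\ge s$, because a stream can consist of a single full sample.

\subsection{Stratified Samples, Spanning Trees and Volume Sampling}

\begin{theorem}\label{thm:rayleigh}
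Weighted stratified sampling, weighted spanning forests and volume sampling can be maintained in space $O(sL^7)$ for an infinite window. For a sliding window, the space is $O(sL^7\log(\Delta nD))$. Here $D=1$ for the first two families, and for volume sampling the vectors are integral with norm at most $D$.
\end{theorem}
\begin{proof}
We first show that adding an element $j$ to a sequence $X$ cannot raise the inclusion probability of another element. Write $g_{X+j}=g_0+z_jg_1$. The polynomials of these families are real stable, so any two elements are negatively correlated~\cite{BBL09}. If $g_0\ne0$, then $g_0=g_X$, and negative correlation gives the claim. If $g_0=0$, then $j$ raises the degree and $g_1$ is a multiple of $g_X$. The multiplier is $w_j$ for a matroid. For volume sampling, it is $w_j$ times the squared distance of the vector from the span of $X$.

We therefore obtain a screening rule by marking $i$ whenever a sample from its current window contains it with probability above $1/2$. In the infinite setting, these probabilities sum to at most $s$, so the rule has size $2s$.

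For the sliding setting, we use a determinant-growth argument as in~\cite{CMP16,WY22}. Scale the weights to lie in $[1,\Delta n^2]$. Deleting the unmarked elements leaves the others marked, so assume that all $m\ge s$ elements are marked. Add them from newest to oldest, and track $g(\one)$.

An element that does not raise the degree more than doubles $g(\one)$. At most $s$ elements raise the degree, and the product of their multipliers is at least $1$. For vectors, this is because the squared distances multiply to a positive integral Gram determinant. By Hadamard's inequality,
\[
2^{m-s}\le g(\one)\le(em/s)^s(\Delta n^2D^2)^s .
\]
Hence $m=O(s\log(\Delta nD))$. Now apply Theorem~\ref{thm:main}(ii).
\end{proof}

\paragraph{Work and Depth.}
We count arithmetic operations. The rule above needs only ranks, coefficients of characteristic polynomials, and elementary symmetric polynomials. So \texttt{insert} has polynomial work and polylogarithmic depth. Queries take polynomial work using the sampler of~\cite{DR10}. For spanning forests, they take polylogarithmic depth using the sampler of~\cite{AHSS21}.

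For stratified sampling of distinct items, there is a cheaper rule. Group the elements by stratum $\sigma$ and by $\lfloor\log_2w_i\rfloor$, and mark the newest $4s_\sigma$ in each group. In any continuation, a sample containing an unmarked $i$ can exchange it for at least $3s_\sigma$ newer elements of weight at least $w_i/2$. Each sample results from at most $s_\sigma$ such exchanges. So $\Pr[i\in S]\le\frac23\Pr[i\notin S]$, and $i$ is not pivotal.

This rule has size $O(s\log(\Delta n))$. After $P_k$ is sorted, each test is a binary search. Thus \texttt{insert} takes polylogarithmic amortized work per element. For the static sampler, build a product tree for $\prod_i(1+w_iz)$ in each stratum by fast polynomial multiplication, and split the quota at random from the root down. A query then takes $\widetilde O(s)$ expected work and polylogarithmic depth.

\subsection{Matroid Bases}

\begin{theorem}\label{thm:matroid}
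For matroids of rank at most $s$, we have $\kappa\le s^2$ in the infinite setting and $\kappa=O(s^2\log\Delta)$ in the sliding setting. In both settings, $\kappa=\Omega(s^2/\log^2s)$. For binary matroids, $\kappa=\Omega(s^{\log_34})$.
\end{theorem}

\paragraph{Upper Bound.}
Suppose $i$ is spanned by each of $t$ disjoint sets of other elements in its window, all of weight at least $w_i/c$. In any continuation, a basis containing $i$ can exchange it for a member of each set. Each basis results from at most $s$ exchanges. Hence $\Pr[i\in S]\le(cs/t)\Pr[i\notin S]$, and $i$ is not pivotal if $t\ge cs$.

In the infinite setting, remove and mark a maximum-weight basis of the remaining elements, $s$ times. Each unmarked element then satisfies the condition with $c=1$. In the sliding setting, group the elements by $\lfloor\log_2w_i\rfloor$. In each group, remove and mark $2s$ bases, each chosen greedily from newest to oldest. Each unmarked element then satisfies the condition with $c=2$. Both rules run in polynomial time, as does the static sampler of~\cite{ALOV19}.

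\paragraph{Lower Bound.}
An element that is pivotal in the infinite setting is also pivotal in the sliding setting, since copies of the older elements can be appended. So we consider only the infinite setting.

Let $t\ge2$, and let $E$ be a set of $m=2t^2+1$ points. For each $i\in E$, independently and uniformly partition $E\setminus\{i\}$ into $2t$ labeled parts of size $t$. Each part together with $i$ is a \emph{line owned by $i$}. Put $u=\lfloor2t\ln(2tm^2)\rfloor+1$, and note that $u>2t$.

\begin{lemma}\label{lem:lines}
For some choice of the partitions, any $u$ lines leave fewer than $u$ points uncovered.
\end{lemma}
\begin{proof}
Fix the labels of $u$ lines, and a set of $u$ points containing none of their owners. Any $k$ parts with the same owner form a uniformly random set of $kt$ among $2t^2$ points. They miss the fixed set with probability at most $(1-u/(2t^2))^{kt}$. So all $u$ lines miss it with probability at most $e^{-u^2/(2t)}$. There are at most $(2tm)^um^u<e^{u^2/(2t)}$ choices, and a union bound completes the proof.
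\end{proof}

Fix such partitions and a point $i\in E$. Add a set $B_i$ of $3u-2t$ new points, lying on exactly the lines not owned by $i$. Any $u$ lines include one of these, so they still leave fewer than $u$ points of $E\cup B_i$ uncovered. For a set $\mathcal J$ of lines, let $C(\mathcal J)$ be their union. Declare $I\subseteq E\cup B_i$ \emph{independent} if
\begin{equation}\label{eq:indep}
|I\setminus C(\mathcal J)|+|\mathcal J|\le3u\qquad\text{whenever }|\mathcal J|\le2u .
\end{equation}

\begin{lemma}
This defines a matroid of rank at most $3u$, whose restriction to $E$ does not depend on $i$.
\end{lemma}
\begin{proof}
The empty set is independent, and so are subsets of independent sets. Taking $\mathcal J=\emptyset$ bounds the rank. For $I\subseteq E$, condition~\eqref{eq:indep} does not involve $B_i$. It remains to verify the exchange axiom.

Fix an independent $I$. Call $\mathcal J$ \emph{tight} if $|\mathcal J|\le2u$ and equality holds in~\eqref{eq:indep}. A tight set has fewer than $u$ lines, since otherwise $|I\setminus C(\mathcal J)|<u$. So~\eqref{eq:indep} applies to the union of two tight sets. Its left side is supermodular in $\mathcal J$, and hence the intersection of two tight sets is tight.

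Suppose $I'$ is independent, $|I'|>|I|$, and $I+j$ is dependent for every $j\in I'\setminus I$. Each such $j$ lies outside $C(\mathcal J_j)$ for some tight $\mathcal J_j$. The intersection $\mathcal J$ of these sets is tight, and $I'\cap C(\mathcal J)\subseteq I$. Also,
\[
|I'\setminus C(\mathcal J)|\le3u-|\mathcal J|=|I\setminus C(\mathcal J)| .
\]
Thus $|I'|\le|I|$, a contradiction.
\end{proof}

Consider $B_i\cup I$ with $I\subseteq E$ and $|I|=2t$. If $\mathcal J$ contains a line not owned by $i$, then~\eqref{eq:indep} holds because $2t+2u\le3u$. Otherwise, \eqref{eq:indep} says that $|I\cap C(\mathcal J)|\ge|\mathcal J|$. By Hall's theorem, $B_i\cup I$ is a basis exactly when $I$ is a system of distinct representatives for the lines owned by $i$. There are $t^{2t}$ such sets without $i$, and $2t\cdot t^{2t-1}$ with $i$.

Now present $E$ with unit weights, and append $B_i$ with weight $\gamma$ on each point. As $\gamma$ grows, the inclusion probability of $i$ tends to $2/3$. So all $2t^2+1$ points are pivotal, while the rank is $3u=O(t\log t)$. This proves $\kappa=\Omega(s^2/\log^2s)$.

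In fact, $\gamma=30um$ suffices. A basis missing $b\in B_i$ can exchange a point of $E$ for $b$, so $\Pr[b\notin S]\le m/\gamma$. Hence $B_i\subseteq S$ with probability at least $9/10$. Replacing weights by repeated items, the memory lower bound holds for uniformly random bases of unweighted streams of length polynomial in $s$.

\paragraph{Binary Matroids.}
Take the affine plane over the field of order $q=2^a$, and represent each of its $q^2$ points by its incidence vector with the lines. Over $\mathbb F_2$, these vectors span a space of dimension $3^a$~\cite{AK92}.

Fix a point $i$, and project this space onto the coordinates of the $q+1$ lines through $i$. The point $i$ maps to the all-ones vector. The other points map to unit vectors, $q-1$ of them to each. Append a basis of the kernel with weights tending to infinity. In the limit, the rest of the sample is a uniform basis of the projected vectors. It contains $i$ with probability
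\[
\frac{(q+1)(q-1)^q}{(q+1)(q-1)^q+(q-1)^{q+1}}=\frac{q+1}{2q}>\frac12 .
\]
So $4^a$ elements are pivotal at rank $3^a$. This completes the proof of Theorem~\ref{thm:matroid}. \qed

\section{Conclusion}

For log-concave designs, the number of pivotal elements determines the memory needed for streaming sampling up to polylogarithmic factors, and one parallel algorithm attains this bound for sliding and infinite windows. Several questions remain: whether the samples can be made exact in comparable memory, what the right exponent is for binary matroids, and whether Theorem~\ref{thm:resample} holds from an arbitrary starting sample without an anchor.

\begin{thebibliography}{MRWZ20}\small\setlength{\itemsep}{0pt}

\bibitem[AD20]{AD20} N.~Anari and M.~Derezi\'nski. Isotropy and log-concave polynomials: Accelerated sampling and high-precision counting of matroid bases. In \emph{FOCS}, 2020.

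\bibitem[ADVY22]{ADVY22} N.~Anari, M.~Derezi\'nski, T.-D.~Vuong, and E.~Yang. Domain sparsification of discrete distributions using entropic independence. In \emph{ITCS}, 2022.

\bibitem[AHSS21]{AHSS21} N.~Anari, N.~Hu, A.~Saberi, and A.~Schild. Sampling arborescences in parallel. In \emph{ITCS}, 2021.

\bibitem[AJK$^+$22]{AJK22} N.~Anari, V.~Jain, F.~Koehler, H.~T.~Pham, and T.-D.~Vuong. Entropic independence: Optimal mixing of down-up random walks. In \emph{STOC}, 2022.

\bibitem[AK92]{AK92} E.~F.~Assmus and J.~D.~Key. \emph{Designs and Their Codes}. Cambridge University Press, 1992.

\bibitem[ALOV19]{ALOV19} N.~Anari, K.~Liu, S.~Oveis Gharan, and C.~Vinzant. Log-concave polynomials II: High-dimensional walks and an FPRAS for counting bases of a matroid. In \emph{STOC}, 2019.

\bibitem[ALV22]{ALV22} N.~Anari, Y.~P.~Liu, and T.-D.~Vuong. Optimal sublinear sampling of spanning trees and determinantal point processes via average-case entropic independence. In \emph{FOCS}, 2022.

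\bibitem[AOV18]{AOV18} N.~Anari, S.~Oveis Gharan, and C.~Vinzant. Log-concave polynomials, entropy, and a deterministic approximation algorithm for counting bases of matroids. In \emph{FOCS}, 2018.

\bibitem[BBL09]{BBL09} J.~Borcea, P.~Br\"and\'en, and T.~M.~Liggett. Negative dependence and the geometry of polynomials. \emph{J. Amer. Math. Soc.}, 22, 2009.

\bibitem[BDM02]{BDM02} B.~Babcock, M.~Datar, and R.~Motwani. Sampling from a moving window over streaming data. In \emph{SODA}, 2002.

\bibitem[BG25]{BG25} J.~Brakensiek and V.~Guruswami. Redundancy is all you need. In \emph{STOC}, 2025.

\bibitem[BH11]{BH11} M.-F.~Balcan and N.~J.~A.~Harvey. Learning submodular functions. In \emph{STOC}, 2011.

\bibitem[BH20]{BH20} P.~Br\"and\'en and J.~Huh. Lorentzian polynomials. \emph{Ann. of Math.}, 192, 2020.

\bibitem[BOZ09]{BOZ09} V.~Braverman, R.~Ostrovsky, and C.~Zaniolo. Optimal sampling from sliding windows. In \emph{PODS}, 2009.

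\bibitem[BS80]{BS80} J.~L.~Bentley and J.~B.~Saxe. Decomposable searching problems I: Static-to-dynamic transformation. \emph{J. Algorithms}, 1, 1980.

\bibitem[CE22]{CE22} Y.~Chen and R.~Eldan. Localization schemes: A framework for proving mixing bounds for Markov chains. In \emph{FOCS}, 2022.

\bibitem[CLM$^+$15]{CLM15} M.~B.~Cohen, Y.~T.~Lee, C.~Musco, C.~Musco, R.~Peng, and A.~Sidford. Uniform sampling for matrix approximation. In \emph{ITCS}, 2015.

\bibitem[CMP16]{CMP16} M.~B.~Cohen, C.~Musco, and J.~Pachocki. Online row sampling. In \emph{APPROX/RANDOM}, 2016.

\bibitem[DPPR17]{DPPR17} D.~Durfee, J.~Peebles, R.~Peng, and A.~B.~Rao. Determinant-preserving sparsification of SDDM matrices with applications to counting and sampling spanning trees. In \emph{FOCS}, 2017.

\bibitem[DR10]{DR10} A.~Deshpande and L.~Rademacher. Efficient volume sampling for row/column subset selection. In \emph{FOCS}, 2010.

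\bibitem[ES06]{ES06} P.~S.~Efraimidis and P.~G.~Spirakis. Weighted random sampling with a reservoir. \emph{Inform. Process. Lett.}, 97, 2006.

\bibitem[GW01]{GW01} B.~G\"artner and E.~Welzl. A simple sampling lemma: Analysis and applications in geometric optimization. \emph{Discrete Comput. Geom.}, 25, 2001.

\bibitem[HS19]{HS19} L.~H\"ubschle-Schneider and P.~Sanders. Communication-efficient (weighted) reservoir sampling from fully distributed data streams. arXiv:1910.11069, 2019.

\bibitem[MRWZ20]{MRWZ20} S.~Mahabadi, I.~Razenshteyn, D.~P.~Woodruff, and S.~Zhou. Non-adaptive adaptive sampling on turnstile streams. In \emph{STOC}, 2020.

\bibitem[NSS$^+$18]{NSS18} T.~D.~Nguyen, M.-H.~Shih, D.~Srivastava, S.~Tirthapura, and B.~Xu. Variance-optimal offline and streaming stratified random sampling. arXiv:1801.09039, 2018.

\bibitem[TT19]{TT19} K.~Tangwongsan and S.~Tirthapura. Parallel streaming random sampling. In \emph{Euro-Par}, 2019. arXiv:1906.04120.

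\bibitem[Vit85]{Vit85} J.~S.~Vitter. Random sampling with a reservoir. \emph{ACM Trans. Math. Software}, 11, 1985.

\bibitem[WY22]{WY22} D.~P.~Woodruff and T.~Yasuda. High-dimensional geometric streaming in polynomial space. In \emph{FOCS}, 2022.

\end{thebibliography}

\end{document}
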